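\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Nil}{\mathrm{Nil}_3}

\begin{document}
\title{Properness of Embedded $H$-Surfaces in $\HH^3$ and Other Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $H\geq 1$, we prove that a complete connected surface of constant mean curvature $H$ embedded in a complete hyperbolic three-manifold is proper if it has finite topology or positive injectivity radius. The same holds for every $H>0$ in simply-connected homogeneous three-manifolds of subexponential volume growth. Both results rest on an intrinsic curvature estimate that is valid in any Riemannian three-manifold.
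\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Colding and Minicozzi~\cite{CM2}, an embedded minimal surface in $\R^3$ that is complete and has finite topology is proper. Meeks and Rosenberg~\cite{MR2} replaced finite topology by positive injectivity radius, and Meeks and Tinaglia~\cite{MT1,MT2} obtained both results for non-zero constant mean curvature in $\R^3$.

Negative ambient curvature changes the picture. Coskunuzer, Meeks and Tinaglia found complete non-proper embedded planes of constant mean curvature $H$ in $\HH^3$ for each $H\in[0,1)$~\cite{CMT1}, and in $\HH^2\times\R$ for each $H\in(0,\frac12)$~\cite{CMT2}. They conjectured that the Euclidean properness theorems hold in a simply-connected homogeneous three-manifold as soon as $2H$ is at least its Cheeger constant. We prove this conjecture in $\HH^3$ and in several other cases. An {\em $H$-surface} will mean a connected, injectively immersed surface of constant mean curvature $H>0$.

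\begin{theorem}\label{main}
Let $\Sigma\subset N$ be a complete $H$-surface with finite topology or positive injectivity radius. Then $\Sigma$ is proper in each of the following cases:
\begin{enumerate}
\item $N$ is a complete hyperbolic three-manifold and $H\geq1$.
\item $N$ is simply-connected and homogeneous, with subexponential volume growth. That is, $N$ is $\R^3$, $\mathbb{S}^2\times\R$, or one of the groups $\mathrm{SU}(2)$, $\Nil$, $\wt{\mathrm{E}}(2)$ with any left invariant metric.
\item $N$ is simply-connected and homogeneous, and its scalar curvature satisfies $\Scal+6H^2>0$.
\end{enumerate}
\end{theorem}

The examples in~\cite{CMT1} show that item~(1) is sharp. The main step is a curvature estimate that needs no symmetry of $N$ and no properness of $\Sigma$. Define the {\em force} $F(\gamma)$ of a closed curve $\gamma$ in an oriented surface to be the integral of its unit conormal, after parallel transport in $N$ along $\gamma$ to its initial point. We write $B(p,r)$ for intrinsic balls and $A$ for the second fundamental form.

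\begin{theorem}\label{estimate}
Let $\cK$ be a compact subset of a Riemannian three-manifold $N$ and let $H,r,\Lambda>0$. There is a constant $C$ with the following property. Let $\Sigma\subset N$ be a complete $H$-surface and $o\in\Sigma\cap\cK$. If $B(o,r)$ is a planar domain and
\begin{equation}\label{force}
|F(\gamma)|\leq \Lambda\,\mathrm{Length}(\gamma)^{3/2}\quad\text{for all closed curves }\gamma\subset B(o,r),
\end{equation}
then $|A|(o)\leq C$.
\end{theorem}

This gives the analogue for $H>0$ of the lamination closure theorem of~\cite{MR2}, and of the finite topology theorem of Meeks and P\'erez~\cite{MP}.

\begin{corollary}\label{closure}
Let $\Sigma\subset N$ be a complete $H$-surface. Then $|A|$ is bounded over compact subsets of $N$ if $\Sigma$ has positive injectivity radius, or if $\Sigma$ has finite topology and $N$ is simply-connected and homogeneous. If $N$ is complete and hyperbolic, then either condition on $\Sigma$ implies that $|A|$ is bounded.
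\end{corollary}

Item~(1) of Theorem~\ref{main}, and curvature estimates for $H$-disks in homogeneous manifolds, were announced by Meeks and Tinaglia as work in progress; see~\cite{CMT1}, \cite[Section~11]{MPT} and~\cite{MRa}. To our knowledge no proofs have appeared. Our argument borrows several ideas. Extending multi-valued graphs, one-sided curvature estimates and arguing at the first bad scale come from~\cite{CM1,CM2}. The role of flux, the fact that helicoids form with multiplicity at most two, and the use of oppositely oriented sheets come from~\cite{MT1}. What is new is a single induction on scales that proves an extension property and an intrinsic one-sided estimate together. It uses Colding--Minicozzi theory only through global theorems about minimal surfaces in $\R^3$.

We do not settle the whole conjecture. We say nothing about $H=0$, and in the spaces of exponential growth other than $\HH^3$ we obtain only item~(3). In $\HH^2\times\R$ this is the range $H>1/\sqrt3$.

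\section{An outline of the proof}

An $H$-surface is oriented by the unit normal $\xi$ in the direction of its mean curvature vector. We write $d$ for its intrinsic distance and $d_N$ for the ambient distance. Its {\em curvature radius} is the $1$-Lipschitz function
\[
\rho(p)=\sup\{t\in(0,1] : |A|\leq 1/t \text{ on } B(p,t)\}.
\]

Under the hypotheses of Theorem~\ref{estimate}, a small helicoid forms near a point of large curvature. We show that its two oppositely oriented spirals extend to a fixed scale and stay very close together. This is impossible when $H>0$.

In Section~3 we formulate the extension property and a companion one-sided estimate, and we blow up at the first scale at which one of them fails. In Section~4 we show that the limit is a helicoid or a foliation by planes with one singular curve. Both properties hold in these two models, which proves Theorem~\ref{estimate}. In Section~5 we verify~\eqref{force} and deduce Theorem~\ref{main} by studying stable limit leaves. The Appendix contains the results on minimal surfaces that we quote, and a gradient estimate.

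\section{Spirals and blow-ups}

\subsection{Two properties}
Fix $N,\cK,H,r,\Lambda$. We may take $r$ as small as we like. Let $\delta$ be the absolute constant of Lemma~\ref{tilt}, and let $\ve$ be an absolute constant much smaller than $\delta^2$. In Sections~3 and~4, $C$ denotes absolute constants independent of $\ve$.

\begin{definition}\label{spiral}
A {\em spiral} at $p\in\Sigma$ with radii $t_0<t_1$ is a pair of disjoint embedded multi-valued graphs
\[
\{(t\cos\theta,t\sin\theta,u_\pm(t,\theta)) : t_0\leq t\leq t_1,\ |\theta|\leq3\pi\}\subset\Sigma,
\]
in some normal coordinates centered at $p$, such that:
\begin{enumerate}[(a)]
\item $\xi$ points up along $u_+$ and down along $u_-$, the value $u_-(t,\theta)$ lies between $u_+(t,\theta)$ and $u_+(t,\theta+2\pi)$, and the curves $t=t_0$ lie in $B(p,2t_0)$.
\item $|u_\pm|\leq\delta t$, $|\nabla u_\pm|\leq\delta$ and $t|\nabla^2u_\pm|\leq\delta^2$. At $t=t_0$ the first two bounds hold with $\delta^2$ in place of $\delta$.
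\item The separations $v_\pm(t,\theta)=u_\pm(t,\theta+2\pi)-u_\pm(t,\theta)$ satisfy
\[
|v_\pm|+t|\nabla v_\pm|+t^2|\nabla^2v_\pm|\leq\delta^2\sqrt{t\,t_0}.
\]
\end{enumerate}
\end{definition}

For a scale $s>0$ and points $p,q_1,q_2,q_3\in\Sigma$, consider the statements:
\begin{enumerate}
\item[\bf (A)] If $\rho(p)\leq\ve s$ and $d_N(p,q_i)\leq\ve s$ for all $i$, then $d(q_i,q_j)<s$ for some $i\neq j$.
\item[\bf (B)] If $\rho(p)\leq\ve s$, then there is a spiral at $p$ with radii $\rho(p)/2\ve$ and $s$.
\end{enumerate}

Suppose Theorem~\ref{estimate} is false, and let $(\Sigma_n,o_n)$ satisfy its hypotheses with $|A|(o_n)\to\infty$. Fix a non-principal ultrafilter. Limits in $n$, and the phrase ``for large $n$'', refer to it.

Put $w(p)=\max\{r-d(o_n,p),0\}$. Let $\lambda_n$ be the supremum of the $\lambda\in(0,1]$ such that (A) and (B) hold on $\Sigma_n$ whenever $s\leq\lambda w$ at all the points involved. Since $\rho$ has a positive lower bound on $B(o_n,r)$, we have $\lambda_n>0$.

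\begin{proposition}\label{scales}
$\lim\lambda_n>0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{estimate}, given Proposition~\ref{scales}]
By (B), there are spirals at $o_n$ with a fixed outer radius and with inner radii tending to zero. By (a), (b), (c) and elliptic estimates, $u_+$ and $u_-$ converge locally smoothly to the same function. Its graph has mean curvature $H$ with respect to both unit normals, which contradicts $H>0$.
\end{proof}

\subsection{Blowing up at the first bad scale}
Assume from now on that $\lambda_n\to0$. Then (A) or (B) fails at some points and some scale $s_n\leq2\lambda_nw_n$, where $w_n>0$ is the minimum of $w$ over those points. In particular $s_n\to0$.

Call a sequence $p_n\in\Sigma_n$ {\em admissible} if $\lim w(p_n)/w_n\geq1$. A sequence at intrinsic distance $O(s_n)$ from an admissible one is admissible. For admissible sequences and large $n$,
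\begin{equation}\label{induction}
\text{(A) and (B) hold at all scales } s\leq s_n/4 .
\end{equation}

Choose an admissible sequence of base points and scales $0<s_n'\leq s_n$. Take normal coordinates at the base points and divide all lengths by $s_n'$. The associated {\em blow-up} $Z$ is the set of admissible sequences with bounded coordinates, where two sequences are identified if their rescaled intrinsic distance tends to zero. It carries a complete limit distance $d$ and a limit function $\rho$, both with values in $[0,\infty]$, and a limit position map $X\colon Z\to\R^3$.

The blow-up is {\em fine} if $s_n'/s_n\to0$. The {\em main} blow-up has $s_n'=s_n$ and is based at the point $p$ where (A) or (B) fails.

A point of $Z$ is {\em singular} if $\rho=0$ there, and {\em regular} otherwise. Let $\cS\subset\R^3$ be the image of the singular points. We record four standard facts.

\begin{enumerate}[(Z1)]
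\item By a diagonal argument, $X(Z)$ and $\cS$ are closed, and $\rho$ has a positive lower bound over each compact subset of $\R^3\setminus\cS$.
\item The regular points form an oriented surface $Z_{\rm reg}$, minimally immersed by $X$. Its compact subdomains are smooth limits of domains in $B(o_n,r)$. So its components have genus zero and, by~\eqref{force}, zero flux.
\item Since $\Sigma_n$ is embedded, sheets of $X(Z_{\rm reg})$ do not cross. By the maximum principle, sheets that meet coincide locally. Thus $\cL=X(Z)\setminus\cS$ is a minimal lamination of $\R^3\setminus\cS$, and $X$ is a covering map over each leaf.
\item If two distinct points over the same point of a leaf $L$ have the same normal, then the universal cover of $L$ is stable. Indeed, over each compact disk in this cover they give two disjoint graphs in $\Sigma_n$ that solve the same equation. The normalized differences converge to a positive Jacobi function.
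\end{enumerate}

On the helicoid $u=a\theta$ one has $|A|=\sqrt2|a|/(a^2+t^2)$. Therefore $\rho|A|=1$ on the axis, and every point $p$ satisfies
\begin{equation}\label{helicoid}
|a|+\mathrm{dist}(p,\text{axis})\leq C\rho(p).
\end{equation}

\section{The structure of the blow-ups}

In this section we prove Proposition~\ref{scales}.

\begin{claim}\label{disk}
Let $q$ be a singular point of a blow-up and $x=X(q)$.
\begin{enumerate}
\item At most two points of $Z$ lie over $x$.
\item There is a minimal graph $\Delta_q\ni x$, with gradient at most $\delta$, over a disk of radius $1/8$ centered at $x$. Each radial arc of $\Delta_q$ has lifts starting at $q$ with either normal, and these lifts are regular away from $q$.
\item If $y\in\Delta_q$ lies at radius $t>0$ and $|X(p)-y|<\ve t/4$, then $\rho(p)\geq\ve t/4$. In particular $\Delta_q\cap\cS=\{x\}$.
\end{enumerate}
If the blow-up is fine, then $\Delta_q$ lies in a plane that meets $\cS$ only at $x$.
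\end{claim}

\begin{proof}
Item~(1) is (A) at a small fixed scale. By~\eqref{induction} there are spirals at $q_n$ with outer radius $s_n/4$, and their rescaled inner radii tend to zero. All their sheets converge to one minimal graph over a punctured disk, and the puncture is removable. This gives item~(2). Over $y$ there are at least three sheets at mutual intrinsic distance at least $t/2$, so (A) at scale $t/4$ gives item~(3).

In a fine blow-up the limit graph is entire, hence a plane, and the proof of item~(3) applies for all $t$.
\end{proof}

Call a blow-up {\em planar} if each $\Delta_q$ lies in a plane $P_x$ with $P_x\cap\cS=\{x\}$, where $x=X(q)$. This includes the case $\cS=\emptyset$. Fine blow-ups are planar.

In a planar blow-up each $P_x\setminus\{x\}$ is a leaf of $\cL$. By (Z3) these planes are parallel. We call them horizontal and denote the height by $z$. Also by (Z3), for large $n$ the spiral at $q_n$ continues over any given compact part of the universal cover of $P_x\setminus\{x\}$. Its sheets keep their order because $\Sigma_n$ is embedded.

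\begin{claim}\label{flat}
Let $Z$ be planar. If $\cS\neq\emptyset$, then every component of $Z_{\rm reg}$ is mapped into a horizontal plane. If $Z_{\rm reg}$ has a non-flat component, then $X(Z)$ is a helicoid and $Z$ consists of one or two copies of it.
\end{claim}

\begin{proof}
Suppose $\cS\neq\emptyset$, and that $z$ is not constant on a component $M$. Then $z(M)$ is an open interval $I$. Since $M$ crosses no plane $P_x$, the region $U=\{z\in I\}$ misses $\cS$. So $U\neq\R^3$, and $W=\overline U\cap\cS$ has at most two points. The image $L=X(M)$ is a leaf of $\cL$, and its closure is a lamination of $\R^3\setminus W$. It is not flat, since $\overline U$ contains only horizontal planes.

If $M$ covers $L$ at most twice, then $L$ has finite genus. By Theorem~\ref{known}(3), its closure is a properly embedded non-flat minimal surface in a half-space. This contradicts Theorem~\ref{known}(4).

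Otherwise (Z4) applies, and $|A|\leq C/\mathrm{dist}(\cdot,W)$ on $L$. By Theorem~\ref{known}(2), the closure of $L$ is a lamination of $\R^3$. Its leaves through points of $W$ lie in $\partial U$, so $L$ is complete. Its universal cover is stable, so $L$ is flat, a contradiction. This proves the first statement.

Now let $M$ be a non-flat component. Then $\cS=\emptyset$ and $L=X(M)$ is complete. By (Z4), at most two points lie over each point of $L$, and if there are two then their normals are opposite. Hence $L$ has finite genus. By Theorem~\ref{known}(3), it is properly embedded and is the only leaf. In particular it is two-sided, so each component of $Z$ maps bijectively onto it. By (Z2) and Theorem~\ref{known}(4), it is a helicoid.
\end{proof}

\begin{claim}\label{column}
Let $Z$ be planar. Each singular point $q$ lies on a path $q(h)$, $h\in\R$, of singular points with
\[
z(q(h))=h,\qquad d(q(h),q(h'))\leq2|h-h'|.
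\]
No regular point lies over $\cS$, and the points at finite distance from $q$ are mapped onto $\R^3$.
\end{claim}

\begin{proof}
Call $p\in\Sigma_n$ {\em axial} if $\rho(p)|A|(p)\geq1/2$. A maximum point of $|A|\,(6\rho(q_n)-d(q_n,\cdot))$ is axial, so we may assume that $q_n$ is axial. By Claim~\ref{flat}, a sequence of axial points at bounded distance from $q_n$ defines a singular point of $Z$.

Let $p_n$ be such a sequence. The blow-up at $p_n$ at scale $\rho(p_n)$ is fine and has a non-flat component, so it is a helicoid. Consider the spiral at $p_n$ given by~\eqref{induction}. At its inner radius it lies on this helicoid, and by~\eqref{helicoid} its normal line there is within $C\ve$ of the axis direction. In $Z$ it converges to a horizontal plane. Its gradient is at most $\delta$ in one fixed coordinate system. Therefore the axis makes an angle less than $1/10$ with the vertical.

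Moving up this axis, we find for large $n$ a {\em successor} of $p_n$, by which we mean an axial point $p_n'$ with
\[
\rho(p_n)\leq d(p_n,p_n')\leq C\rho(p_n),\qquad z(p_n')-z(p_n)\geq\tfrac12 d(p_n,p_n').
\]

Fix $R$. Starting at $q_n$, pass to successors until the total rescaled length exceeds $R$ or no successor exists. This takes finitely many steps, because $\rho$ is bounded below on compact subsets of $\Sigma_n$. Every sequence of points chosen from these chains is singular. So the steps tend to zero uniformly, and the last point has a successor for large $n$. Thus the length exceeds $R$. Letting $R\to\infty$ diagonally, and arguing in the same way downwards, gives the path.

A regular point over $X(q)$ would be a limit of almost horizontal disks in $\Sigma_n$ of fixed size and bounded curvature. The chains, joined up by geodesics of $\Sigma_n$, would cross these disks. This contradicts embeddedness. Finally, the sheets issuing from $q(h)$ cover the plane $\{z=h\}$.
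\end{proof}

\begin{claim}\label{planar}
The main blow-up is planar.
\end{claim}

\begin{proof}
Let $q$ be singular, $x=X(q)$, and let $L$ be the leaf of $\cL$ containing $\Delta_q\setminus\{x\}$.

\smallskip
\noindent{\bf Step 1: $L$ is a limit leaf.}
Describe points near $x$ by their radius $t$ and their height $v$ above the graph $\Delta_q$. There is $\kappa>0$ with the following property. If $y\in X(Z)$ has $t\leq\kappa$ and $0<v\leq\kappa t$, then its leaf contains a point with radius $2t$ and height in $(0,\sqrt2\,v]$.

To see this, take a sequence of points with $t\to0$ and $v/t\to0$, and rescale by $1/t$. By Claim~\ref{disk}(3) and the Harnack inequality, their leaves are graphs over larger and larger parts of the universal cover of the punctured tangent plane of $\Delta_q$. The normalized heights converge to a positive harmonic function on this cover. The cover is conformally $\mathbb{C}$, so the function is constant. This proves the property.

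By Claim~\ref{column}, in a fine blow-up at $q_n$ in which $q_n$ stays singular, the points at finite distance from the base point cover $\R^3$. By a diagonal argument, $X(Z)$ is $o(t)$-dense in the ball of radius $t$ about $x$ as $t\to0$. So there are points $y$ as above with $t$ arbitrarily small. Iterating the property gives points of $\cL$ with radius in $[\kappa,2\kappa]$ and arbitrarily small positive height. Hence $L$ is a limit leaf, and its two-sided cover is stable.

\smallskip
\noindent{\bf Step 2: $L$ is a plane minus a discrete set.}
A divergent path $\gamma\subset L$ of finite length converges to a point $x'=X(q')$ with $q'$ singular. We show that a tail of $\gamma$ lies in $\Delta_{q'}$. If not, a tail lies strictly on one side of $\Delta_{q'}$, say above it.

No sequence of points of $\cS$ converges to $x'$ from above $\Delta_{q'}$. For if one did, then near $x'$ the disks through these points would lie strictly above $\Delta_{q'}$ and converge to it. The path $\gamma$ would meet one of them near $x'$, would then stay in it, and could not converge to $x'$.

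So, in a small ball about $x'$, the part of $L$ above $\Delta_{q'}$ is complete away from $x'$ and the boundary of the ball. By stability it satisfies $|A|(y)\leq C/|y-x'|$ near $x'$. By Theorem~\ref{known}(2), its closure together with $\Delta_{q'}$ is a lamination across $x'$. Then a tail of $\gamma$ lies in the local leaf through $x'$, which is $\Delta_{q'}$. This is a contradiction.

Thus $L$ becomes a complete minimal surface after adding isolated points. Points have zero capacity, so its two-sided cover remains stable, and it is a plane $P$. The set $P\cap\cS$ is discrete, and $\Delta_{q'}\subset P$ for every singular point $q'$ over it.

\smallskip
\noindent{\bf Step 3: $P\cap\cS=\{x\}$.}
Otherwise let $x'$ be a nearest other point of $P\cap\cS$. Every point of $Z$ over $x$ or $x'$ is singular. Indeed, a regular point over $\cS$ would persist in a fine blow-up with $s_n'/s_n\to0$ slowly enough, contrary to Claim~\ref{column}.

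By Claim~\ref{disk}(2), from each point over $x$ we can lift the segment $[x,x']$ with upward normal. From each point over $x'$ we can lift $[x',x]$ with downward normal. Alternate these lifts. By Claim~\ref{disk}(1), a closed curve results. Its conormal is the same unit vector on all of its segments, since the normal and the direction of travel change sign together.

This curve is a limit of closed curves $\gamma_n\subset B(o_n,r)$ with lengths $\ell_n\to0$ and $|F(\gamma_n)|/\ell_n\to1$. This contradicts~\eqref{force}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{scales}]
We work in the main blow-up. Its base point $p$ has $\rho(p)\leq\ve$. By Claims~\ref{flat} and~\ref{planar}, there are two possibilities. Either $Z$ is one or two copies of a helicoid, or $Z_{\rm reg}$ is flat and there is a singular point $q$ with $d(p,q)\leq2\rho(p)$.

Suppose that (A) fails. Then there are $q_1,q_2,q_3\in Z$ at mutual distance at least $1$ with $|X(q_i)-X(p)|\leq\ve$. In the helicoid case two of them lie in the same copy. By~\eqref{helicoid} they are joined, along rulings and the axis, by a path of length at most $C\ve$.

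In the singular case $\cS$ is the image of the path of Claim~\ref{column}. From $q_i$, lift the horizontal segment leading to $\cS$. The lift ends at a singular point. Follow the path of singular points through it to the height of $q$. This joins $q_i$ to a point over $X(q)$ by a path of length at most $C\ve$. By Claim~\ref{disk}(1), two of the three end points agree. In both cases $1\leq C\ve$, which is false.

So (B) fails. Put $t_0=\rho(p)/2\ve$. We reach a contradiction by finding the required spiral for large $n$.

\smallskip
\noindent{\bf Case A:} $\rho(p)>0$.
In the helicoid case, use coordinates whose vertical direction is that of the axis. By~\eqref{helicoid}, the pitch and the distance from $p$ to the axis are at most $C\ve t_0$. So the sheets nearest to $p$ satisfy Definition~\ref{spiral} on $[t_0,1]$ with strict inequalities, and the same is true in $\Sigma_n$.

In the singular case $d(p,q)\leq4\ve t_0$. Continue the spiral at $q_n$ over the annulus with radii $t_0$ and $1$ centered at $p$. The functions $u_\pm$ converge smoothly to a constant of size at most $4\ve t_0$, so again they form a spiral.

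\smallskip
\noindent{\bf Case B:} $\rho(p)=0$.
By~\eqref{induction} there is a spiral at $p_n$ with the correct inner radius and with outer radius $1/4$. It converges to the plane $P_{X(p)}$, whose slope in the coordinates of the spiral is at most $\delta/2$ by Lemma~\ref{tilt}. Continue it over compact parts of the universal cover of the punctured plane. Then (a) and (b) hold up to radius $1$.

Each separation $v_\pm$ is a nowhere zero difference of two solutions of the same equation. As in Step~1 above, $v_\pm/v_\pm(1/8,0)$ converges smoothly to the constant $1$. Therefore (c) at $t=1/8$ implies (c) on $[1/4,1]$ for large $n$.

This completes the proofs of Proposition~\ref{scales} and Theorem~\ref{estimate}.
\end{proof}

\section{Properness}

\subsection{The proof of Corollary~\ref{closure}}
Let $\gamma\subset\Sigma$ be a closed curve of small length $\ell$, lying in a fixed compact subset of $N$. Since $|F(\gamma)|\leq\ell$, only short curves matter in~\eqref{force}.

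Suppose $\Sigma$ has positive injectivity radius. Then small intrinsic balls are disks, and their curvature is bounded above by the Gauss equation. So the geodesic cone over $\gamma$ from one of its points has area $O(\ell^2)$. The divergence theorem on this cone, applied to coordinate vector fields, gives $|F(\gamma)|=O(\ell^2)$. Thus Theorem~\ref{estimate} applies.

Suppose $\Sigma$ has finite topology and $N$ is simply-connected and homogeneous. It suffices to verify~\eqref{force} in an annular end $E$. Let $\eta$ be the conormal of $\gamma$ and let $D$ be a chain in $N$ bounded by $\gamma$. With suitable orientations, the flux
\[
\Phi_\gamma(Y)=\int_\gamma\langle\eta,Y\rangle-2H\int_D\iota_Y\mathrm{vol},\qquad Y\text{ a Killing field},
\]
depends only on the homology class of $\gamma$ in $E$~\cite{HLR}. In $\mathbb{S}^2\times\R$ it is defined up to integer multiples of the contribution of a slice. Hence the fluxes of simple closed curves in $E$ lie in a closed discrete set.

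With $D$ a small cone we have $\Phi_\gamma(Y)=\langle F(\gamma),Y(\gamma(0))\rangle+O(\ell^2)$. So $\Phi_\gamma=0$ for short simple curves, and $|F(\gamma)|=O(\ell^2)$. Any short closed curve splits into simple ones after a perturbation, so~\eqref{force} holds.

If $N$ is hyperbolic, lift $\Sigma$ to $\HH^3$, where the constant in Theorem~\ref{estimate} does not depend on $\cK$. Positive injectivity radius passes to covers. A lift of an annular end is an annulus or is simply-connected, so on it $\Phi_\gamma=m\Phi_0$ for a fixed $\Phi_0$ and some $m\in\mathbb{Z}$.

The Killing form of $\mathfrak{so}(3,1)$ induces an invariant quadratic form $Q$ on fluxes. At any point of $\HH^3$, it is the squared norm on transvections minus the squared norm on rotations. Computing at $\gamma(0)$ gives
\[
m^2Q(\Phi_0)=|F(\gamma)|^2+O(\ell^3),
\]
uniformly in the position of $\gamma$. For small $\ell$ the left side must vanish. So~\eqref{force} holds with one constant $\Lambda$, and $|A|$ is bounded. \qed

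\subsection{Limit leaves}
Let $\Sigma$ be as in Theorem~\ref{main}, and suppose it is not proper. Some sequence $p_k$ diverges in $\Sigma$ while $(p_k,\xi(p_k))$ converges. By Corollary~\ref{closure}, the sheets through the $p_k$ converge to a complete surface of mean curvature $H$, called a {\em limit leaf}.

The union of the limit leaves is closed. They cross neither each other nor $\Sigma$, and sheets that touch with the same normal coincide. Each limit leaf is stable~\cite{MPR1,MT3}, meaning that its Jacobi operator
\[
J=\Delta+|A|^2+\mathrm{Ric}(\xi,\xi)=\Delta-K+\tfrac12(\Scal+4H^2+|A|^2)
\]
is non-positive on compactly supported functions. By~\cite{RST}, the limit leaves have uniformly bounded curvature.

If $\Scal+6H^2>0$, the universal cover of a limit leaf is a sphere~\cite{Ro}. Nearby sheets of $\Sigma$ then close up, so $\Sigma$ is compact, a contradiction. This proves item~(3), and item~(1) for $H>1$.

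\subsection{Hyperbolic manifolds and $H=1$}
Let $\wt\Sigma\subset\HH^3$ be the full preimage of $\Sigma$. It is embedded and non-proper, and has bounded curvature. Its limit leaves are stable, hence horospheres~\cite{Si}. In the upper half-space model put $b=\log x_3$. We may assume that the sheets through some divergent sequence $p_k\in\wt\Sigma$ converge to $\{b=0\}$.

Fix a small $a>0$, and for large $k$ let $\Omega$ be the component of $\wt\Sigma\cap\{|b|<a\}$ containing $p_k$. The curvature is bounded and $\wt\Sigma$ does not cross $\{b=0\}$. So $\nu=\langle\xi,\nabla b\rangle$ is close to $1$ on $\Omega$. We show that $b$ is constant on $\Omega$. By the maximum principle we may assume that $b$ has no zeros there.

First, $\Omega$ is a vertical graph; the argument follows~\cite{MR1}. Suppose a path in $\Omega$ joins a point to another point on the same vertical line, nearer to $\{b=0\}$. It projects to a loop. The successive lifts of this loop are trapped between the path and $\{b=0\}$, so they all exist, and none is closed. They converge monotonically to a closed curve in a limit leaf. That leaf is simply-connected, so nearby lifts are closed, a contradiction.

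On $\Omega$ one computes
\[
\Delta b=-(1-\nu)^2\leq0,\qquad \Delta e^b=2e^b\,\nu(1-\nu)\geq0 .
\]
Consider $a-b$ if $b>0$, and $e^b-e^{-a}$ if $b<0$. This is a bounded positive subharmonic function on a plane domain, for a metric uniformly equivalent to the flat one. It tends to zero at the boundary of the domain. By the logarithmic cutoff argument it is constant.

Thus the $p_k$ lie on infinitely many horospheres $\{b=b_k\}\subset\wt\Sigma$ with $b_k\to0$. Since $\Sigma$ is connected, they are images of one another under deck transformations fixing $\infty$. But the dilation factors of a discrete group fixing $\infty$ form a discrete subgroup of $\R^+$. This contradiction proves item~(1).

\subsection{Subexponential growth}
Item~(3) covers $\R^3$ and $\mathbb{S}^2\times\R$, so let $N$ be $\mathrm{SU}(2)$, $\Nil$ or $\wt{\mathrm{E}}(2)$. Here $c$ and $C$ denote positive constants that may depend on $\Sigma$.

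The manifold $N$ has no foliation by surfaces of mean curvature $H$. The unit normal of such a foliation would have divergence $-2H$. This is impossible if $N$ is compact, and otherwise forces exponential volume growth.

Let $\mathfrak a$ be the space of right invariant fields given, in the three cases, by the whole Lie algebra, its center, and its two-dimensional abelian ideal. It has an $\mathrm{Ad}$-invariant inner product, so its unit vectors are uniformly bounded Killing fields. On a limit leaf put
\[
f_0=\max\{\langle Y,\xi\rangle : Y\in\mathfrak a,\ |Y|=1\}.
\]
This is a bounded, non-negative maximum of Jacobi functions. So $Jf_0$ is a non-negative measure.

\begin{claim}\label{mass}
There is $R>0$ such that $Jf_0$ has mass at least $c$ in every ball of radius $R$ in a limit leaf.
\end{claim}

\begin{proof}
Otherwise left translates of limit leaves converge to a complete surface $L$, with stable universal cover, on which $Jf_0=0$. By the maximum principle, $f_0\equiv\langle Y,\xi\rangle$ for one unit $Y\in\mathfrak a$. So the elements of $\mathfrak a$ orthogonal to $Y$ are tangent to $L$. This is impossible in $\mathrm{SU}(2)$, which has no two-dimensional subalgebra.

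If $\inf f_0>0$, then $L$ covers the simply-connected orbit space of $Y$. The images of $L$ under the flow of $Y$ then foliate $N$, which is impossible.

If $\inf f_0=0$, a further limit has $f_0\equiv0$. In $\wt{\mathrm{E}}(2)$ this limit is a coset of the abelian normal subgroup, which is minimal. In $\Nil$ it is a flat vertical cylinder with $J=\Delta+4H^2$, whose universal cover is unstable. Both are contradictions.
\end{proof}

The limit leaves have bounded geometry. By Claim~\ref{mass} and the standard heat kernel bounds, the function $f=e^{J}f_0$ satisfies
\begin{equation}\label{sub}
c\leq f\leq C,\qquad|\nabla f|\leq C,\qquad Jf\geq c .
\end{equation}

The limit leaves do not foliate $N$. So some limit leaf $L$ is isolated, on one side, from the limit sheets with nearly the same normal. Let $g>0$ be the normal distance on that side to the first such sheet, with $g=\infty$ if there is none nearby. Where $g$ is small, the Harnack inequality and elliptic estimates give $|\nabla g|\leq Cg$ and $|Jg|\leq Cg^2$.

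Put $v=\min\{g/f,a\}$ with $a>0$ small. Since $\mathrm{div}(f^2\nabla(g/f))=fJg-gJf$, we obtain from~\eqref{sub}, in the sense of distributions,
\begin{equation}\label{gap}
\mathrm{div}(f^2\nabla v)\leq-c\,v\,\mathbf 1_{\{v<a\}},\qquad |\nabla v|\leq C\,v\,\mathbf 1_{\{v<a\}} .
\end{equation}
The open normal segments of length $fv$ cover each point of $N$ at most twice, once for each orientation of the nearby sheets. Hence the integral of $v$ over intrinsic balls of $L$ grows subexponentially.

We may therefore test~\eqref{gap} with $\varphi^2$, where $\varphi=e^{-\kappa d(p,\cdot)}$, $p\in L$ and $\kappa>0$. This gives
\[
c\int_{\{v<a\}}v\varphi^2\leq C\kappa\int_{\{v<a\}}v\varphi^2 .
\]
Taking $\kappa$ small shows that $v\equiv a$. So $L$ has subexponential area growth. The stability inequality for $f\varphi$ now reads
\[
\int_L (fJf)\,\varphi^2\leq\kappa^2\int_Lf^2\varphi^2,
\]
which contradicts~\eqref{sub} for small $\kappa$. This proves item~(2) and completes the proof of Theorem~\ref{main}.

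\section{Appendix}

We first state the results on minimal surfaces used in Section~4.

\begin{theorem}\label{known}\
\begin{enumerate}
\item The two-sided cover of a limit leaf of a minimal lamination is stable~\cite{MPR1}. If a two-sided stable minimal surface in $\R^3$ contains a compact intrinsic ball of radius $t$, then $|A|\leq C/t$ at its center~\cite{Sc}. If the surface is complete, it is a plane~\cite{FS}.
\item A minimal lamination of a ball punctured at $x$ that satisfies $|A|(y)\leq C/|y-x|$ extends to a minimal lamination of the ball~\cite{MPR2}.
\item Let $W\subset\R^3$ be finite. If a minimal lamination of $\R^3\setminus W$ has a non-flat leaf of finite genus, then it has no other leaf, and the closure of that leaf is a smooth properly embedded minimal surface in $\R^3$~\cite{MPR3}.
\item A connected, properly embedded, non-flat minimal surface in $\R^3$ lies in no half-space~\cite{HM}. If it has zero flux, it has one end~\cite{CMW}. If it also has genus zero, it is a helicoid~\cite{MR1}.
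\end{enumerate}
\end{theorem}

The next lemma shows that a spiral cannot tilt gradually, however large the ratio of its radii.

\begin{lemma}\label{tilt}
There is an absolute constant $\delta\in(0,1/100)$, and there is $t_*>0$ depending on $N,\cK,H$, such that every spiral near $\cK$ with $t_1\leq t_*$ satisfies $|\nabla u_\pm|\leq\delta/2$.
\end{lemma}

\begin{proof}
Let $u$ be $u_+$ or $u_-$. Below, $C$ is absolute and independent of $\delta$. For $t_*$ small, the mean curvature equation in normal coordinates gives
\[
t|\Delta u|\leq C\delta^2\,t|\nabla^2u|+\delta^2t/t_1,
\]
where derivatives are Euclidean. Put $\zeta=\log t+i\theta$ and $f=u_{x_1}-iu_{x_2}$, so that $|f_{\bar\zeta}|=t|\Delta u|/2$. The function
\[
g(t,\theta)=f(t,\theta)-\frac{\theta}{2\pi}\bigl(f(t,2\pi)-f(t,0)\bigr),\qquad0\leq\theta\leq2\pi,
\]
is Lipschitz on a piece of the flat cylinder $\mathbb{C}/2\pi i\mathbb{Z}$. By (b) and (c) of Definition~\ref{spiral}, on this cylinder
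\[
|\nabla g|\leq C\delta^2,\qquad |g_{\bar\zeta}|\leq C\delta^2|\nabla g|+C\delta^2\bigl(\sqrt{t_0/t}+t/t_1\bigr).
\]
Extend $g$ to the whole cylinder, keeping the first bound, so that it is constant on each side beyond distance one from this piece.

Let $\|\cdot\|$ be the sum of the $L^2$ norms over the cells $j\leq\log t\leq j+1$. We have $\|\nabla g\|\leq C\|g_{\bar\zeta}\|$. Indeed, the Fourier coefficients of $g$ in $\theta$ satisfy $g_k'-kg_k=2(g_{\bar\zeta})_k$. For $k\neq0$, the function $kg_k$ is therefore a convolution of $(g_{\bar\zeta})_k$ with a kernel bounded by $2|k|e^{-|kx|}$. As an operator on $L^2$ from cell $j$ to cell $j'$, this convolution has norm at most $Ce^{-|j-j'|}$, uniformly in $k$.

Hence $\|\nabla g\|\leq C\delta^2\|\nabla g\|+C\delta^2$, and so $\|\nabla g\|\leq C\delta^2$ for small $\delta$. It follows that the means of $g$ over circles differ by at most $C\delta^2$. The oscillation of $\nabla u$ at a fixed radius is at most $C\delta^2$, and $|\nabla u|\leq\delta^2$ at $t_0$. Therefore $|\nabla u|\leq C\delta^2\leq\delta/2$.
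\end{proof}

\end{document}
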